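\documentclass[leqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Hartshorne's embedding problem]{Hartshorne's embedding problem (classifying the surfaces\\ through a curve) via subadjunction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a smooth curve of genus $g\geq 2$ on a K3 or abelian surface $X$ with no genus one fibration. We show that a smooth projective surface which contains $C$ with self-intersection greater than $100\sqrt g$ either is ruled with $C$ as a section, or dominates $X$ by a rational map which is the identity on $C$. The order $\sqrt g$ is optimal. We also find the optimal order for all surfaces with numerically trivial canonical class.
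\end{abstract}

\maketitle

\section{Introduction}\label{sec.1}
The question studied here goes back to Hartshorne \cite{Har69}: given a smooth curve $C$, which surfaces contain $C$ with large self-intersection? We answer it for the curves that lie on a K3, Enriques, abelian or bielliptic surface.

We work over $\mathbb C$. Throughout, $C$ is a smooth connected projective curve of genus $g\geq2$, and surfaces are projective, and smooth unless stated otherwise. An embedding $C\subset S$ is \emph{trivial} if $C$ is a section of a morphism $S\to C$ with rational general fibre. When $(C^2)_S>0$, the \emph{width} of the embedding is the positive integer
\[
w(S,C)\coloneqq\min\{F\cdot C\colon F \text{ is a non-zero nef effective divisor on } S\}.
\]

\begin{Thm}\label{main.1}
Let $C$ be a curve on a surface $X$ with $K_X\equiv0$, and put
\[
\lambda\coloneqq\max\left\{\sqrt g,\ \frac{2g-2}{w(X,C)}\right\}.
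\]
Let $S$ be any surface which contains $C$ with $(C^2)_S>100\lambda$. Then either the embedding $C\subset S$ is trivial, or there is a dominant rational map $f\colon S\dashrightarrow X$ which is the identity on $C$ and satisfies
\[
\deg f\leq\frac{2g-2}{(C^2)_S-50\lambda}.
\]
If $X$ has no genus one fibration, then $\lambda=\sqrt g$.
\end{Thm}

Nothing is assumed about the Kodaira dimension of $S$, the Picard group of $X$, or the position of $C$ in its linear system. Both alternatives occur. Trivial embeddings exist with any self-intersection. If the class of $C$ is divisible by $\delta$ in $\operatorname{Pic}(X)$, then the cyclic cover of degree $\delta$ branched along $C$ contains $C$ with self-intersection $(2g-2)/\delta$, so the bound for $\deg f$ is asymptotically attained.

Theorem \ref{main.1} implies that $(C^2)_S\leq100\lambda$ on every rational surface $S$ through $C$. The next result shows that the threshold is sharp up to the value of the constant, and that both terms in $\lambda$ are needed. We do not determine the best constant.

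\begin{Prop}\label{sharp}\leavevmode
\begin{itemize}
\item[(a)] For every integer $d\geq4$, there is a curve of genus $g=d^2+1$ on a K3 surface of Picard rank one which also lies on a rational surface with self-intersection $12\sqrt{g-1}$.
\item[(b)] For all integers $3\leq a\leq b$, there is a curve $C$ of genus $2ab+1$ on a K3 surface $X$, with $a\leq w(X,C)\leq2a$, which also lies on a rational surface with self-intersection $8(a+b)>2\lambda$.
\end{itemize}
\end{Prop}

We deduce Theorem \ref{main.1} from a comparison between two arbitrary embeddings. Intersection numbers on a normal surface are taken in the sense of Mumford.

\begin{Thm}\label{main.2}
Suppose $C$ lies on two surfaces $X$ and $S$, with $m\coloneqq(C^2)_X>0$ and $n\coloneqq(C^2)_S>0$. Put $w\coloneqq w(X,C)$ and $\mu\coloneqq\max\{0,\mu_{\max}(\Omega_X|_C)\}$. Let $A$ be a real number such that $0<A<\min\{n,\ m+n-2g+2\}$ and
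\begin{equation}\label{condition}
\left(1+\frac{3\mu}{A}\right)^{2}\left(\frac{144m}{A^2}+\frac{36m}{wA}\right)<1.
\end{equation}
Then there are a normal surface $Z$ containing $C$, and morphisms $p\colon Z\to X$ and $r\colon Z\to S$ which are the identity on $C$, such that
\[
(C^2)_Z\geq m+n-2g+2-A.
\]
At least one of $p$ and $r$ is surjective.
\end{Thm}

For surfaces of any Kodaira dimension, this says that two embeddings of large width are commensurable as soon as their self-intersections add up to a little more than $2g$.

\begin{Thm}\label{main.3}
For every $\epsilon>0$, there is a constant $c(\epsilon)$ with the following property. Suppose $C$ lies on surfaces $S_1$ and $S_2$ with positive self-intersections $n_1$ and $n_2$. Assume that $n_1+n_2\geq(2+2\epsilon)g$, and that $g$ and both widths are at least $c(\epsilon)$. Then there are a normal surface $Z$ containing $C$ and surjective morphisms $p_i\colon Z\to S_i$, which are the identity on $C$, such that
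\[
\deg p_i\leq\frac{n_i}{n_1+n_2-(2+\epsilon)g}.
\]
\end{Thm}

At the threshold $2g$ itself the degrees cannot be bounded, see Remark \ref{threshold}.

\subsection{Previous work}
Hartshorne \cite[Theorem 4.1]{Har69} proved that every embedding with $C^2>4g+5$ is trivial. For hyperplane sections, Ciliberto and Dedieu \cite{CD} classified the surfaces with $C^2\geq4g-4$, and this was continued by Ciliberto, Dedieu and Mendes Lopes \cite{CDML}. These results concern the range $C^2>2g-2$, in which adjunction forces the surface to be ruled.

The value $C^2=2g-2$ has mostly been studied by comparing surfaces of one fixed type. Ciliberto, Lopez and Miranda \cite{CLM} showed that a general hyperplane section of a general K3 surface of genus $11$ or at least $13$ lies on only one K3 surface. Mukai \cite{Muk} proposed to recover that surface from vector bundles on the curve; see \cite{ABS} for general curves, and \cite{Fey,CLW} for arbitrary curves on K3 surfaces of Picard rank one. Ciliberto, Dedieu and Sernesi \cite{CDS} described the surfaces with a given canonical curve as a hyperplane section in terms of the Wahl map. Curves on Enriques and abelian surfaces are studied in \cite{CDGK} and \cite{CFP}. In all of these, the normal bundle of the curve has degree $2g-2$.

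Below $2g-2$, surfaces of general type appear. The theorems of Serrano \cite{Ser} and Paoletti \cite{Pao} extend a pencil from $C$ to the surface when its degree is small compared with $C^2$. They do not help for a hyperplane section of a general K3 surface, which has no pencil of degree less than $g/2+1$. Theorem \ref{main.1} applies to these curves, and reaches self-intersections of order $\sqrt g$ with an absolute constant.

\subsection{The strategy of the proof}
Embed $C$ diagonally in the fourfold $Y=X\times S$. Its conormal bundle is an extension of $\Omega_X|_C$ by a line bundle of degree $-n$. Hence the Harder--Narasimhan slopes of $\Omega_X|_C$ bound the number of sections of a line bundle on an infinitesimal neighbourhood of $C$. This kind of count is due to Hartshorne \cite{Har68}. In Proposition \ref{divisor} it produces a $\mathbb Q$-divisor of degree $A$ on $C$ which has multiplicity at least three along $C$. Since few conditions are imposed, no component through $C$ is forced to have a large coefficient.

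We then use log canonical centres and subadjunction, following Kawamata \cite{Kaw97,Kaw98}. The divisor gives a centre of dimension at most two which contains $C$. The genus of $C$ is too large for $C$ itself to be a centre. So the centre is a surface, and subadjunction shows that $C$ has large self-intersection on it. Finally the Hodge index theorem bounds the degrees of its two projections, as in Nori's weak Lefschetz theorem \cite{Nor}.

\subsection*{Plan of the paper}
Section \ref{sec.2} collects the facts we need on normal surfaces and log canonical centres. Section \ref{sec.3} contains the count of conditions and the construction of the divisor. Theorem \ref{main.2} is proved in Section \ref{sec.4}, and the remaining results in Section \ref{sec.5}.

\section{Normal surfaces and log canonical centres}\label{sec.2}
This section recalls the known results on which the proofs rest, and draws two simple consequences.

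\subsection{Curves on normal surfaces}
Let $Z$ be a normal surface and $\pi\colon Z'\to Z$ a resolution. The Mumford pull-back $\pi^*D$ of a Weil divisor $D$ is the unique $\mathbb Q$-divisor which pushes forward to $D$ and is orthogonal to the exceptional curves. It is effective if $D$ is. One sets $D\cdot D'=\pi^*D\cdot\pi^*D'$, so the Hodge index theorem holds on $Z$.

Suppose $C\subset Z$, and let $\tilde C$ be its strict transform on the minimal resolution $Z'$. There $\pi^*(K_Z+C)-(K_{Z'}+\tilde C)$ is effective and exceptional. Intersecting with $\tilde C$ gives
\begin{equation}\label{adjunction}
(K_Z+C)\cdot C\geq2g-2.
\end{equation}

A morphism between two surfaces containing $C$ which is the identity on $C$ either is surjective or has image $C$.

\begin{Lem}\label{hodge}
Suppose $C$ lies on a normal surface $Z$ and on a smooth surface $X$, with positive self-intersection on both. Let $p\colon Z\to X$ be a surjective morphism which is the identity on $C$.
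\begin{itemize}
\item[(a)] We have $\deg p\leq (C^2)_X/(C^2)_Z$.
\item[(b)] If there is also a morphism $Z\to C$ which is the identity on $C$, then
\[
w(X,C)\leq 2(C^2)_X/(C^2)_Z.
\]
\end{itemize}
\end{Lem}
\begin{proof}
The divisor $N\coloneqq p^*C$ is nef, with $N^2=(\deg p)(C^2)_X$ and $N\cdot C=(C^2)_X$. The Hodge index inequality $N^2\,(C^2)_Z\leq(N\cdot C)^2$ gives (a).

For (b), let $F$ be a general fibre of $Z\to C$, so that $F\cdot C=1$. Write $F\equiv sC+F_0$ and $N\equiv tC+N_0$ with $F_0$ and $N_0$ orthogonal to $C$. Then $s=1/(C^2)_Z$ and $t=(C^2)_X/(C^2)_Z$. As $F^2\geq0$ and $N^2\geq0$, we have $-F_0^2\leq s^2(C^2)_Z$ and $-N_0^2\leq t^2(C^2)_Z$. The Cauchy--Schwarz inequality on $C^\perp$ yields
\[
F\cdot N=st(C^2)_Z+F_0\cdot N_0\leq2st(C^2)_Z=2(C^2)_X/(C^2)_Z.
\]
The divisor $p_*F$ is non-zero, effective and nef, and $p_*F\cdot C=F\cdot N$.
\end{proof}

\subsection{Trivial embeddings}
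A trivial embedding with positive self-intersection has width one, because a fibre meets $C$ once.

\begin{Thm}[{\cite[Theorem 4.1]{Har69}}]\label{hartshorne}
If $(C^2)_S>4g+5$, then the embedding $C\subset S$ is trivial.
\end{Thm}

\begin{Lem}\label{retraction}
Suppose $(C^2)_S>0$ and there is a rational map $S\dashrightarrow C$ which is the identity on $C$. Then the embedding $C\subset S$ is trivial.
\end{Lem}
\begin{proof}
The map is a morphism because $g>0$, and its fibres are connected because it has a section. Assume that the general fibre has positive genus, and let $S'\to C$ be the relatively minimal model. The image $C'$ of $C$ in $S'$ is a section, and $(C')^2\geq(C^2)_S>0$. But $K_{S'/C}$ is nef, by the canonical bundle formula if the fibres have genus one and by Arakelov's theorem \cite{Ara} otherwise. Hence $(C')^2=-K_{S'/C}\cdot C'\leq0$, a contradiction.
\end{proof}

\subsection{Subadjunction}
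Let $Y$ be a smooth variety and $\Delta$ an effective $\mathbb Q$-divisor on it. A \emph{log canonical centre} of $(Y,\Delta)$ is a subvariety $W$ which is the centre of a divisor of discrepancy $-1$, and at whose generic point the pair is log canonical. There are finitely many of them. If $(Y,\Delta)$ is log canonical, then every minimal log canonical centre is normal \cite[Theorem 1.6]{Kaw97}.

We need subadjunction for pairs which may fail to be log canonical along part of the centre. The following is contained in a theorem of Fujino and Hashizume.

\begin{Thm}[{\cite[Theorem 1.2]{FH}}]\label{subadjunction}
Let $Y$ be smooth and projective, let $W$ be a log canonical centre of $(Y,\Delta)$, and let $\nu\colon Z\to W$ be the normalisation. Then
\[
\nu^*(K_Y+\Delta)\sim_{\mathbb Q}K_Z+B+M,
\]
where $B$ is effective and $M$ is the push-forward of a nef $\mathbb Q$-divisor on a resolution of $Z$. Every component of $B$ with coefficient greater than one is mapped by $\nu$ into the locus where $(Y,\Delta)$ is not log canonical.
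\end{Thm}

\section{An upper bound for the number of conditions}\label{sec.3}
In this section and the next, we keep the notation and the hypotheses of Theorem \ref{main.2}. The conditions on $A$ are open, and decreasing $A$ strengthens the conclusion. So we may assume that $A$ is rational.

Embed $C$ diagonally in $Y\coloneqq X\times S$, with ideal sheaf $\mathcal I$. The divisors $P\coloneqq C\times S$ and $Q\coloneqq X\times C$ are nef. They satisfy
\[
P^3\equiv Q^3\equiv0,\qquad P^2Q^2=mn,\qquad P\cdot C=m,\qquad Q\cdot C=n.
\]
Consider the nef $\mathbb Q$-divisor
\[
L\coloneqq\alpha P+\beta Q,\qquad\text{where}\quad\alpha\coloneqq\frac{A}{2m}\quad\text{and}\quad\beta\coloneqq\frac{A}{2n}.
\]
Then
\begin{equation}\label{numbers}
L\cdot C=A\qquad\text{and}\qquad L^4=6\alpha^2\beta^2mn=\frac{3A^4}{8mn}.
\end{equation}
For every positive integer $k$ such that $kL$ is integral, put $V_k\coloneqq H^0(Y,\mathcal O_Y(kL)\otimes\mathcal I^{3k})$.

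\begin{Lem}\label{count}
Let $\phi\coloneqq144m(A+3\mu)^2/A^4$. Then
\[
\dim V_k\geq(1-\phi)\frac{L^4}{24}k^4+O(k^3).
\]
\end{Lem}
\begin{proof}
The curve $C$ is a section of the projection $Q=X\times C\to C$, so its conormal bundle in $Q$ is $\Omega_X|_C$. This gives an exact sequence
\[
0\to\mathcal O_C(-Q)\to\mathcal I/\mathcal I^2\to\Omega_X|_C\to0.
\]
Therefore $\mathcal O_Y(kL)\otimes\mathcal O_Y/\mathcal I^{3k}$ has a filtration whose factors are the bundles
\[
E_{i,l}\coloneqq\mathcal O_C(kL-iQ)\otimes\Sym^l(\Omega_X|_C),\qquad i,l\geq0,\quad i+l<3k.
\]
The bundle $E_{i,l}$ has rank $l+1$. In characteristic zero $\mu_{\max}(\Sym^lE)=l\,\mu_{\max}(E)$, so
\[
\mu_{\max}(E_{i,l})\leq kA-in+l\mu\leq k(A+3\mu)-in.
\]
Any bundle $E$ on $C$ satisfies $h^0(E)\leq\rk(E)\max\{0,\mu_{\max}(E)+1\}$. Indeed, a bundle of negative maximal slope has no sections, and twisting down by a point lowers $h^0$ by at most the rank. Hence the codimension of $V_k$ in $H^0(Y,\mathcal O_Y(kL))$ is at most
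\[
\sum_{l=0}^{3k-1}(l+1)\sum_{i\geq0}\max\{0,\ k(A+3\mu)+1-in\}=\frac{9k^2}{2}\cdot\frac{k^2(A+3\mu)^2}{2n}+O(k^3).
\]
By \eqref{numbers}, the leading term equals $\phi L^4k^4/24$. Since $L$ is nef, we have $h^0(Y,\mathcal O_Y(kL))=L^4k^4/24+O(k^3)$, and the claim follows.
\end{proof}

Next we show that it is more expensive to vanish along a divisor through $C$.

\begin{Lem}\label{volume}
Let $G\neq Q$ be a prime divisor on $Y$ which contains $C$. Then
\[
\vol(L-G)<(1-\phi)L^4.
\]
Moreover, $\phi<1$.
\end{Lem}
\begin{proof}
Put $x\coloneqq w/A$. Condition \eqref{condition} says that $\phi\,(1+\frac1{4x})<1$, that is,
\begin{equation}\label{phi}
\frac{1}{1+4x}<1-\phi.
\end{equation}
In particular, $\phi<1$.

The divisor $G$ dominates $S$. Otherwise it would be the product of $X$ with a curve containing $C$, and so would equal $Q$. Thus for general $s\in S$, the restriction $F$ of $G$ to $X\times\{s\}$ is a non-zero effective divisor, whose numerical class does not depend on $s$. We claim that $F$ is nef. If $F\cdot\Gamma<0$ for an integral curve $\Gamma\subset X$, then $G$ contains $\Gamma\times\{s\}$ for general $s$, so $G=\Gamma\times S$. As $G$ contains $C$, this forces $F=\Gamma=C$, which contradicts $m>0$. Hence $F\cdot C\geq w$.

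We have $L^3\equiv3\alpha^2\beta P^2Q+3\alpha\beta^2PQ^2$. Here $G\cdot P^2Q\geq0$ since $P$ and $Q$ are nef, and $G\cdot PQ^2=n\,(F\cdot C)$. It follows that
\begin{equation}\label{degree}
\frac{G\cdot L^3}{L^4}\geq\frac{3\alpha\beta^2nw}{6\alpha^2\beta^2mn}=x.
\end{equation}

If $L-G$ is not big, there is nothing more to prove. Otherwise, by Fujita's approximation theorem \cite[Theorem 11.4.4]{Laz}, its volume is the supremum of $H^4$ over all decompositions $\pi^*(L-G)\equiv H+E$, where $\pi$ is a projective birational morphism, $H$ is ample and $E$ is effective. The Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{Laz} gives
\[
H^4\,(L^4)^3\leq(H\cdot\pi^*L^3)^4\leq\big((L-G)\cdot L^3\big)^4,
\]
and $(L-G)\cdot L^3>0$. Combining this with \eqref{degree}, we find that $x<1$ and
\[
\frac{\vol(L-G)}{L^4}\leq(1-x)^4\leq e^{-4x}\leq\frac1{1+4x}.
\]
Now apply \eqref{phi}.
\end{proof}

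\begin{Prop}\label{divisor}
There is an effective $\mathbb Q$-divisor $D\sim_{\mathbb Q}L$ on $Y$ such that $\mult_CD\geq3$, and every prime divisor which contains $C$ has coefficient less than one in $D$.
\end{Prop}
\begin{proof}
Since $\phi<1$, Lemma \ref{count} gives an integer $k_0$ and a non-zero section $\sigma\in V_{k_0}$. Let $G_1,\dots,G_t$ be the components of $\operatorname{div}(\sigma)$, other than $Q$, which contain $C$. Take $k=jk_0$ with $j\gg0$. By Lemmas \ref{count} and \ref{volume},
\[
h^0\big(Y,\mathcal O_Y(kL-kG_i)\big)<\dim V_k\qquad\text{for }1\leq i\leq t.
\]
Let $\tau\in V_k$ be general, and set $D\coloneqq\frac1k\operatorname{div}(\tau)$. Then $\mult_CD\geq3$, and each $G_i$ has coefficient less than one in $D$.

As $\sigma^j\in V_k$, every fixed component of $V_k$ is a component of $\operatorname{div}(\sigma)$. So by Bertini's theorem, a prime divisor which is not a component of $\operatorname{div}(\sigma)$ has coefficient at most $1/k$ in $D$.

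It remains to bound the coefficient $\gamma$ of $Q$. Since $D-\gamma Q$ is effective,
\[
0\leq(L-\gamma Q)\cdot P^2Q=(\beta-\gamma)mn.
\]
Hence $\gamma\leq\beta=A/(2n)<1$.
\end{proof}

\section{The log canonical centre}\label{sec.4}
We now obtain the surface $Z$ from the singularities of the divisor $D$ along $C$.

\begin{proof}[Proof of Theorem \ref{main.2}]
Put $\theta\coloneqq m+n-2g+2-A$, which is positive by assumption. Let $D$ be as in Proposition \ref{divisor}, and let $c$ be its log canonical threshold at the generic point of $C$. The curve $C$ has codimension three and $\mult_CD\geq3$, so blowing up $C$ shows that $c\leq1$. Set $\Delta\coloneqq cD$. By adjunction on $X$ and on $S$, and by \eqref{numbers},
\begin{equation}\label{canonical}
(K_Y+\Delta)\cdot C=(2g-2-m)+(2g-2-n)+cA\leq2g-2-\theta.
\end{equation}

The pair $(Y,\Delta)$ is log canonical, but not Kawamata log terminal, at the generic point of $C$. Hence some log canonical centre contains $C$. Let $W$ be minimal among such centres. Every prime divisor through $C$ has coefficient less than one in $\Delta$, so $\dim W\leq2$. If $W=C$, then Theorem \ref{subadjunction} gives $(K_Y+\Delta)\cdot C\geq2g-2$, which contradicts \eqref{canonical}. Therefore $W$ is a surface.

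Remove from $Y$ the locus where the pair is not log canonical, and all log canonical centres which do not contain $C$. The resulting open set $U$ meets $C$, and $W\cap U$ is a minimal log canonical centre of the log canonical pair $(U,\Delta|_U)$. So $W$ is normal at the generic point of $C$. Let $\nu\colon Z\to W$ be the normalisation. The strict transform of $C$ in $Z$ is finite and birational over the smooth curve $C$, so we may identify it with $C$. Composing $\nu$ with the two projections of $Y$ gives morphisms $p\colon Z\to X$ and $r\colon Z\to S$ which are the identity on $C$.

Apply Theorem \ref{subadjunction} to $W$, and write $B=bC+B'$, where $B'$ is effective and does not contain $C$. We have $0\leq b\leq1$, because the pair is log canonical at the generic point of $C$. Clearly $B'\cdot C\geq0$. If $M=\pi_*M'$ with $M'$ nef on a resolution of $Z$, then $M\cdot C=M'\cdot\pi^*C\geq0$ as well. Using \eqref{adjunction}, we obtain
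\[
(K_Y+\Delta)\cdot C\geq(K_Z+bC)\cdot C\geq2g-2-(1-b)(C^2)_Z.
\]
Comparing with \eqref{canonical} gives $(1-b)(C^2)_Z\geq\theta>0$. Hence $0<1-b\leq1$, and $(C^2)_Z\geq\theta$ as required.

Finally, if neither $p$ nor $r$ were surjective, then $Z=W=C\times C$, with $C$ as the diagonal. This is impossible, since the diagonal has self-intersection $2-2g<0$.
\end{proof}

\section{The final results}\label{sec.5}
To apply Theorem \ref{main.2} when $K_X\equiv0$, we need to control $\mu$ and $w$. The first part of the next lemma uses the argument of Bogomolov's restriction theorem \cite[Section 7.3]{HL}. For stability of the restricted tangent bundle of a K3 surface under further hypotheses, see \cite{DH}.

\begin{Lem}\label{ktrivial}
Let $C$ be a curve on a surface $X$ with $K_X\equiv0$.
\begin{itemize}
\item[(a)] We have $\mu_{\max}(\Omega_X|_C)\leq24$.
\item[(b)] If $X$ has no genus one fibration, then $w(X,C)\geq2\sqrt{g-1}$.
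\end{itemize}
\end{Lem}
\begin{proof}
Note that $C^2=2g-2>0$ and $c_2(X)\leq24$. By Yau's theorem, every ample class on $X$ contains a Ricci-flat K\"ahler metric. So $\Omega_X$ is semistable with respect to every ample class, and hence with respect to the nef class $C$.

Assume that (a) fails. The bundle $\Omega_X|_C$ has degree zero, so it has a quotient line bundle $N$ with $\deg N<-24$. The kernel $E$ of $\Omega_X\to N$ is a rank two bundle on $X$ with
\[
c_1(E)\equiv-C\qquad\text{and}\qquad c_2(E)=c_2(X)+\deg N<0.
\]
Thus $c_1(E)^2>4c_2(E)$. By Bogomolov's theorem, $E$ has a saturated subsheaf $\mathcal O_X(-F)$ such that $C-2F$ has positive degree on every ample class. This gives $F\cdot C\leq C^2/2$. Semistability of $\Omega_X$ gives $F\cdot C\geq0$. By the Hodge index theorem, $F^2\leq(F\cdot C)^2/C^2\leq(F\cdot C)/2$. Therefore $c_2(E)\geq F\cdot C-F^2\geq0$, a contradiction.

In (b), the surface $X$ is K3 or abelian, since Enriques and bielliptic surfaces always have a genus one fibration. On a K3 or abelian surface, a non-zero nef effective divisor of square zero gives a genus one fibration. So every non-zero nef effective divisor $F$ has $F^2\geq2$, and the Hodge index theorem yields $(F\cdot C)^2\geq2(2g-2)$.
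\end{proof}

\begin{proof}[Proof of Theorem \ref{main.1}]
The last statement follows from Lemma \ref{ktrivial}, part (b). Write $n=(C^2)_S$ and $w=w(X,C)$. If $g\leq256$, then $n>100\sqrt g>4g+5$, and the embedding is trivial by Theorem \ref{hartshorne}.

Assume $g>256$. We apply Theorem \ref{main.2} with $m=2g-2$ and $A=50\lambda$. Then $800<A<n/2$, and $\mu\leq24$ by Lemma \ref{ktrivial}. Moreover $A^2\geq2500g$ and $wA\geq50m$. So the left hand side of \eqref{condition} is at most
\[
\left(1+\frac{72}{800}\right)^2\left(\frac{288}{2500}+\frac{36}{50}\right)=1.1881\times0.8352<1.
\]
We obtain $Z$, $p$ and $r$ with
\[
(C^2)_Z\geq n-A>\frac n2>A.
\]

We claim that $r$ is surjective. Otherwise $r$ has image $C$ and $p$ is surjective. Then Lemma \ref{hodge}, part (b), gives $w\leq2m/A\leq w/25$, which is absurd. Now part (a) of the same lemma, applied to $r$, shows that $\deg r\leq n/(C^2)_Z<2$. Thus $r$ is birational.

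The inverse of $r$ is defined at the generic point of $C$, so the rational map $f\coloneqq p\circ r^{-1}\colon S\dashrightarrow X$ is the identity on $C$. If $p$ has image $C$, the embedding $C\subset S$ is trivial by Lemma \ref{retraction}. Otherwise $f$ is dominant, and Lemma \ref{hodge} gives $\deg f=\deg p\leq(2g-2)/(n-A)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $T$ be $\mathbb P^2$ or $\mathbb P^1\times\mathbb P^1$, and let $h\in H^0(T,-2K_T)$ be very general. The double cover $\pi\colon X\to T$ given by $y^2=h$ is a K3 surface. Choose a divisor $H$ on $T$ such that $H$ and $H+K_T$ are very ample. For general sections $u\in H^0(T,H)$ and $v\in H^0(T,H+K_T)$, the curve
\[
C\coloneqq\{u+yv=0\}\subset X
\]
is a general member of $|\pi^*H|$. It is therefore smooth and connected, of genus $g=H^2+1$.

The image of $C$ in $T$ is the curve $\overline C=\{u^2=hv^2\}\in|2H|$. The set $\Sigma=\{u=v=0\}$ consists of $H\cdot(H+K_T)$ transverse intersection points, at which $h$ does not vanish. So $\overline C$ has a node at each of them. On $\overline C\setminus\Sigma$ we have $v\neq0$, and the formula $y=-u/v$ inverts the map $C\to\overline C$. Let $S$ be the blow-up of $T$ along $\Sigma$. It is a rational surface, the strict transform of $\overline C$ is isomorphic to $C$, and
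\[
(C^2)_S=4H^2-4H\cdot(H+K_T)=-4H\cdot K_T.
\]

For (a), take $T=\mathbb P^2$ and $H$ of degree $d$. Then $X$ has Picard rank one, $g=d^2+1$ and $(C^2)_S=12d$.

For (b), take $T=\mathbb P^1\times\mathbb P^1$ and $H$ of bidegree $(a,b)$. Then $g=2ab+1$ and $(C^2)_S=8(a+b)$. We have $C\equiv aE_1+bE_2$, where $E_1$ and $E_2$ are the pull-backs of the two rulings. Since $E_1+E_2$ is ample, every non-zero effective divisor has degree at least $a$ on $C$. Also $E_2\cdot C=2a$. Hence $a\leq w(X,C)\leq2a$. It follows that $\lambda\leq4b$, so $(C^2)_S>2\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.3}]
We may assume $n_1\leq n_2$ and $c(\epsilon)\geq2$. Then neither embedding is trivial, so $n_i\leq4g+5\leq7g$ by Theorem \ref{hartshorne}. We apply Theorem \ref{main.2} with $X=S_1$, $S=S_2$ and $A=\epsilon g$. We have $n_2\geq(1+\epsilon)g>A$ and
\[
n_1+n_2-2g+2-A>n_1+n_2-(2+\epsilon)g\geq\epsilon g.
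\]
The bundle $\Omega_{S_1}|_C$ is an extension of $\omega_C$ by a line bundle of negative degree, so $\mu<2g$. Thus the left hand side of \eqref{condition} is at most
\[
\left(1+\frac6\epsilon\right)^2\left(\frac{1008}{\epsilon^2g}+\frac{252}{\epsilon\,w(S_1,C)}\right),
\]
which is less than one if $c(\epsilon)$ is large enough. We obtain a normal surface $Z$ with $(C^2)_Z\geq n_1+n_2-(2+\epsilon)g$, and morphisms $p_i\colon Z\to S_i$ of which at least one is surjective. If the other had image $C$, then by Lemma \ref{hodge}, part (b), one of the widths would be at most $14/\epsilon$. We exclude this by taking $c(\epsilon)>14/\epsilon$. So both morphisms are surjective, and part (a) of the lemma bounds their degrees.
\end{proof}

\begin{Rem}\label{threshold}
Let $S_1$ and $S_2$ be a very general pair of surfaces of degree $d\geq5$ in $\mathbb P^3$, and let $C=S_1\cap S_2$. Then $n_1=n_2=d^3$ and $2g-2=2d^3-4d^2$, so $n_1+n_2>2g$. Both widths equal $d^2$ by the Noether--Lefschetz theorem. However, every correspondence which dominates both surfaces has degree at least $d-2$ over each of them, by the argument of Lazarsfeld and Martin \cite{LM}. Indeed, the two primitive Hodge structures are simple and not isomorphic, so the correspondence acts as zero on holomorphic two-forms. Its general fibre then satisfies the Cayley--Bacharach condition for $\mathcal O(d-4)$, and so has at least $d-2$ points. Hence the degrees in Theorem \ref{main.3} admit no uniform bound under the weaker hypothesis $n_1+n_2>2g$.
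\end{Rem}

\end{document}
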